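\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ot}{\otimes}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Quantum $R$ matrices of chiral Potts type]
{Quantum $\boldsymbol{R}$ matrices of chiral Potts type\\
for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
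\maketitle

\begin{center}{\bf Abstract}\end{center}

The chiral Potts model and its $sl_n$ generalization solve the Yang-Baxter
equation with spectral parameters on curves of high genus.
We construct such solutions for every simple Lie algebra $\g$.
They intertwine representations of the untwisted quantum affine algebra at an
$N$th root of unity, and the smallest has $N^{h^\vee-1}$ local states.
Their curves come from Weyl group covers of the line with
$2\,\mathrm{rank}\,\g$ branch points.
For $C^{(1)}_n$ the smallest solution acts on cyclic $q$-oscillator
representations.

\section{Introduction}

Let $S$ be an algebraic variety. An $R$ matrix on $S$ is a rational function
$R(s,s')$ with values in $GL(\C^d\ot\C^d)$ that obeys the Yang-Baxter equation
\begin{equation}\label{ybe}
R_{12}(s_1,s_2)R_{13}(s_1,s_3)R_{23}(s_2,s_3)
=R_{23}(s_2,s_3)R_{13}(s_1,s_3)R_{12}(s_1,s_2).
\end{equation}
At generic $q$, every quantum affine algebra supplies solutions on a rational
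curve. The chiral Potts model \cite{AMPTY,BPA} needs a curve of genus greater
than one. Its $R$ matrix intertwines cyclic representations of
$U_q(A^{(1)}_1)$ at a root of unity \cite{BS}, and it extends to
$U_q(A^{(1)}_{n-1})$ \cite{BKMS,DJMM1}.

The extension is a three dimensional model whose $n$ layers are closed
periodically \cite{BB}. At generic $q$, Kuniba and Okado \cite{KO} closed the
layers of a three dimensional model with boundary vectors instead. They obtained
$R$ matrices for $q$-oscillator representations of other affine types,
including $C^{(1)}_n$. This suggests that curves of high genus are not confined
to type $A$, and it raises the following problem. Find the analogue of the
chiral Potts model for an arbitrary simple Lie algebra $\g$.
The difficulty is that, at a root of unity, $V\ot V'$ and $V'\ot V$ are in
general not isomorphic. One has to find the special families of representations
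for which they are.

We solve this problem for all untwisted types. Theorem \ref{th:main} is the
main result. To each nonzero dominant element $\lambda$ of the coroot lattice it
attaches an $R$ matrix with $d=N^{\langle\rho,\lambda\rangle}$, defined on a
finite cover of an explicit curve $X_\lambda$. No gauge transformation brings it
down to a curve of genus smaller than that of $X_\lambda$. For example, the
smallest solution for $C_n$ has $N^n$ states and $X_\lambda$ has genus
$(2n-1)(N-1)$. For $E_8$ these numbers are $N^{29}$ and $456N-239$.
The theorem also allows several points of such curves on each line, as in the
vertex form of the chiral Potts model.

The construction has a classical part and a quantum part. The central character
of a representation is a rational loop in the group $G$ of $\g$ \cite{BK}.
We first construct families of commuting loops whose singular points move
freely. We then show that, for representations of the least possible dimension,
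commutativity of the loops suffices for an intertwiner to exist.

The closest earlier work is Tarasov's \cite{T}. He proved the corresponding
criterion for generic cyclic monodromy matrices of $sl_n$ by separation of
variables, and Lemma \ref{le:rigid} follows his idea.
Outside type $A^{(1)}$, the only solutions of this kind known to us are those
for the rank one algebra $U_q(A^{(2)}_2)$ \cite{DJMM2}. The recent papers
\cite{Kas,Y} also concern $sl_n$. We use two substantial published results,
the description of the center by Beck and Kac \cite{BK} and the difference
operator representations of \cite{GKLO,FT}. Moving representations along
symplectic leaves is the method of \cite{DKP,BK}. The use of Weyl group covers
comes from the theory of spectral curves \cite{Kan,Do}.

Our $R$ matrices are determined as the unique solutions of linear intertwining
equations. We do not obtain product formulas or positivity for their entries,
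and we do not treat the twisted algebras.

Section \ref{sec:loops} introduces the curves and the commuting loops.
Section \ref{sec:rep} treats the representations of least dimension and their
tensor products. Section \ref{sec:main} states and proves the main theorem, and
relates the case $C^{(1)}_n$ to \cite{KO}. Appendix \ref{app:lem} proves the
lemmas used in Section \ref{sec:rep}. Appendix \ref{app:sharp} shows that the
families are maximal and that the number of branch points is forced.

The following notation is fixed. The Lie algebra $\g$ has rank $r$, adjoint
group $G$, opposite Borel subgroups $B_\pm$, torus $T=B_+\cap B_-$ with Lie
algebra $\ft$, and Weyl group $W$. We write $[b]$ for the $T$ component of
$b\in B_\pm$, $T[2]$ for the $2$-torsion of $T$, and $x^\lambda\in T$ for the
value of a coweight $\lambda$ at $x$. The symbols $\rho,\theta,h^\vee,Q^\vee$
denote the Weyl vector, the highest root, the dual Coxeter number and the coroot
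lattice. Short roots have square length $2$, and
\[
a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle,\qquad
b_{ij}=(\alpha_i,\alpha_j),\qquad q_i=q^{b_{ii}/2},\qquad
[m]_q=\frac{q^m-q^{-m}}{q-q^{-1}}.
\]
The integer $N\ge3$ is odd and prime to $h^\vee$, and is also prime to $3$ for
$G_2$. Then $(b_{ij})$ is invertible modulo $N$, and $N$ exceeds every
$|a_{ij}|$ and every coefficient of $\theta$. Finally $\ve$ is a primitive
$N$th root of unity and $\ve_i=\ve^{b_{ii}/2}$.

\section{Commuting loops from Weyl group covers}\label{sec:loops}

\subsection{Rational loops}
Let $\widetilde\Omega$ be the group of $L\in G(\C(u))$ that are regular at $0$
and $\infty$, with $L(0)\in B_+$ and $L(\infty)\in B_-$. Let $\Omega$ be the
subgroup defined by $[L(0)][L(\infty)]=1$. For each $a\in\C^\times$ there is a
unique dominant coweight $\lambda_a$ such that
\[
L\in G[[u-a]]\,(u-a)^{-\lambda_a}\,G[[u-a]].
\]
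We call $D=(\lambda_a)_a$ the \emph{type} of $L$, and call $a$ \emph{singular}
if $\lambda_a\ne0$. When two loops have no common singular point, the type of
their product is the sum of their types. Put
\[
D_i(u)=\prod_a(u-a)^{\langle\alpha_i,\lambda_a\rangle},\qquad
\sum_a\lambda_a=\sum_iv_i\alpha_i^\vee,\qquad |D|=\sum_iv_i.
\]
Let $\Omega_D\subset\Omega$ be the set of loops of type $D$, and let
$K=G(\C[u^{\pm1}])$.

\begin{lemma}\label{le:leaf}
Suppose $\Omega_D\neq\emptyset$. Then $v_i\in\Z_{\ge0}$, and $\Omega_D$ is the
intersection of $\Omega$ with a double coset of $K$. It is a smooth variety of
dimension $2|D|$. Right multiplication by $T[2]$ permutes its connected
components transitively.
\end{lemma}

\begin{proof}
The coset $LK$ is determined by its image in
\[
\mathcal G=\prod_a G[[u-a]](u-a)^{-\lambda_a}G[[u-a]]\big/G[[u-a]].
\]
This variety is smooth and irreducible, of dimension
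$\sum_a\langle2\rho,\lambda_a\rangle=2|D|$. The root subgroups of $K$ generate
a transitive group on it, because Laurent polynomials have arbitrary jets at
finitely many points.

A point of $\mathcal G$ is a $G$-bundle on $\PP^1$ trivialized off the singular
points. It comes from $\Omega_D$ exactly when the bundle is trivial and a global
trivialization $L$ satisfies $L(0)L(\infty)^{-1}\in B_+B_-$. Both conditions are
open, and the first forces $\sum\lambda_a\in Q^\vee$. The requirement
$L\in\Omega$ reduces the constant ambiguity of $L$ to $T[2]$. So $\Omega_D$ is a
$T[2]$-torsor over an open subset of $\mathcal G$.
\end{proof}

\subsection{The curves}
Fix distinct $u_1,\dots,u_r\in\C^\times$ and small nonzero
$\delta_1,\dots,\delta_r$. Take copies of $\PP^1$ indexed by $W$, slit along the
segments $[u_j-\delta_j,u_j+\delta_j]$. Glue sheet $w$ to sheet $ws_j$ across
the $j$th slit. This gives a connected Galois cover $u:\Sigma\to\PP^1$ with
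group $W$ and $2r$ branch points.

For a nonzero dominant coweight $\lambda$ with stabilizer $W_\lambda$, set
\[
C_\lambda=\Sigma/W_\lambda,\qquad
X_\lambda=\{(p,z)\in C_\lambda\times\PP^1\mid z^N=u(p)\}.
\]
The cover $X_\lambda\to C_\lambda$ is totally ramified at the $2|W\lambda|$
points over $0$ and $\infty$. Hence $X_\lambda$ is irreducible, of genus at
least $(N-1)(|W\lambda|-1)\ge2$. The Riemann-Hurwitz formula for the function
$z$ gives the exact value
\begin{equation}\label{genus}
g(X_\lambda)=1-|W\lambda|
+\frac N2\sum_{j=1}^r\#\{\mu\in W\lambda\mid\langle\alpha_j,\mu\rangle\ne0\}.
\end{equation}

\subsection{Commuting loops}
Let $\lambda_1,\dots,\lambda_m$ be nonzero dominant coweights with
\begin{equation}\label{Lambda}
\Lambda=\lambda_1+\dots+\lambda_m=\sum_jv_j\alpha_j^\vee\in Q^\vee .
\end{equation}

\begin{proposition}\label{pr:comm}
If the $\delta_j$ are small enough, there is a commutative subgroup
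$\cT\subset\widetilde\Omega$ with an embedding $L\mapsto t_L$ into the group of
$W$-equivariant rational maps $\Sigma\to T$, such that the following hold.

\emph{(i)} Near each unramified point of $\Sigma$, the loop $L$ is conjugate to
$t_L$ by a holomorphic $G$-valued function independent of $L$.

\emph{(ii)} Consider the pairs $(\mathbf p,L)\in\prod_lC_{\lambda_l}\times\cT$
such that the $u(p_l)\in\C^\times$ are distinct and are not branch points, $L$
is regular elsewhere, and $t_L$ has order $-\lambda_l$ at the points of $\Sigma$
over $p_l$. They form a constructible set whose projection to
$\prod_lC_{\lambda_l}$ is dominant with finite fibers.
\end{proposition}

\begin{proof}
Fix disjoint discs $\mathbb D_j\subset\C^\times$ centered at $u_j$. Let $O$ be
the complement in $\PP^1$ of the closed concentric discs of half the radius.
On $\mathbb D_j$ write $\tau=u-u_j$, $\delta=\delta_j$ and
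$y=\sqrt{\tau^2-\delta^2}$, choosing the branch close to $\tau$ on the annulus
$O\cap\mathbb D_j$. Put
\[
J=\begin{pmatrix}\tau&\delta\\-\delta&-\tau\end{pmatrix},\qquad
g=\frac1{\sqrt{1-\eta^2}}\begin{pmatrix}1&-\eta\\-\eta&1\end{pmatrix},\qquad
\eta=\frac{\delta}{\tau+y}.
\]
On the annulus $g^{-1}Jg=\mathrm{diag}(y,-y)$, and $g\to1$ as $\delta\to0$.
Let $\varphi_j:SL_2\to G$ be the $j$th root homomorphism.

Glue a $G$-bundle on $\PP^1$ with the transition functions $\varphi_j(g)$.
The trivial bundle is rigid. So for small $\delta_j$ there are holomorphic maps
$F:O\to G$ and $F_j:\mathbb D_j\to G$ with $F=F_j\varphi_j(g)$ on the annuli,
and with $F(0)$ and $F(\infty)$ close to $1$. Multiplying them on the left by a
common constant, we arrange $F(0)\in B_+$ and $F(\infty)\in B_-$.

Let $\cT$ consist of the rational loops $L$, regular at $0$ and $\infty$, for
which $t_L=F^{-1}LF$ takes values in $T$. It is a commutative subgroup of
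$\widetilde\Omega$. The substitution $y\mapsto-y$ exchanges the eigenlines of
$J$. Therefore $FT$ continues to an equivariant meromorphic, hence rational, map
$\Sigma\to G/T$, holomorphic at the unramified points. This continues $t_L$ to
$\Sigma$ and proves (i).

For (ii), define a vector bundle $\mathcal E$ on $\PP^1$ as follows. Its sections
over $O$ are the holomorphic $\ft$-valued functions. Its sections over
$\mathbb D_j$ are the expressions $\xi'+y\,\xi''\alpha_j^\vee$, where $\xi'$ and
$\xi''$ are holomorphic on $\mathbb D_j$ with values in $\ker\alpha_j$ and $\C$.
When all $\delta_j$ vanish, $\mathcal E$ is the sheaf of $\ft$-valued functions
$\xi$ with $\alpha_j(\xi(u_j))=0$ for each $j$. This is
$\mathcal O(-1)^{\oplus r}$. By semicontinuity, $H^1(\PP^1,\mathcal E)=0$ for
small $\delta_j$.

Take distinct $a_1,\dots,a_m\in\C^\times$ outside the closures of the discs, and
put
\[
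t_0=\prod_l(u-a_l)^{-\lambda_l}\prod_j(u-u_j)^{v_j\alpha_j^\vee}.
\]
It is regular at $\infty$ by \eqref{Lambda}. On the $j$th annulus, the product
of $t_0$ and $((\tau+y)/\delta)^{-v_j\alpha_j^\vee}$ has winding number zero, so
it has a holomorphic logarithm. These logarithms form a \v Cech cocycle of
$\mathcal E$, which must be a coboundary. Thus there is a holomorphic
$\xi:O\to\ft$ such that $t=t_0e^{\xi}$ has the form
\[
t=\Bigl(\frac{\tau+y}{\delta}\Bigr)^{v_j\alpha_j^\vee}
\exp(\xi'+y\,\xi''\alpha_j^\vee)
\]
on the $j$th annulus. There we obtain
\[
FtF^{-1}=F_j\;\varphi_j\Bigl(\frac{\tau+J}{\delta}\Bigr)^{v_j}
\exp\bigl(\xi'+\xi''d\varphi_j(J)\bigr)\,F_j^{-1}.
\]
Since $\det(\tau+J)=\delta^2$, the right side is holomorphic on all of
$\mathbb D_j$. Hence $L=FtF^{-1}$ is meromorphic on $\PP^1$ and belongs to $\cT$.
So pairs $(\mathbf p,L)$ exist for all $\mathbf p$ in a nonempty analytic open
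set.

The loops in (ii) have bounded degree. The conditions on them are algebraic,
because $\Sigma\to G/T$ is rational. The set of pairs is therefore constructible,
and its projection is dominant. The ratio of two loops with the same
$\mathbf p$ is regular on $\PP^1$ by (i), hence constant. Its image under the
embedding lies in the finite group $T^W$.
\end{proof}

\subsection{Examples}\label{ss:ex}
Our $R$ matrices will have $d=N^{\langle\rho,\Lambda\rangle}$. The smallest
choice is $\Lambda=\theta^\vee$, for which $d=N^{h^\vee-1}$. Taking $m=1$ and
$\lambda=\theta^\vee$, formula \eqref{genus} gives the following values.
\[
\begin{array}{c|c|c}
\g&d&g(X_\lambda)\\ \hline
B_r&N^{2r-2}&(r-1)(4r-5)N-2r(r-1)+1\\
C_r&N^{r}&(2r-1)(N-1)\\
D_r&N^{2r-3}&r(4r-7)N-2r(r-1)+1\\
G_2&N^{3}&5N-5\\
F_4&N^{8}&30N-23\\
E_6&N^{11}&126N-71\\
E_7&N^{17}&231N-125\\
E_8&N^{29}&456N-239
\end{array}
\]
For $A_r$ one can split $\theta^\vee=\varpi_1^\vee+\varpi_r^\vee$ and take $m=2$.
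Then $d=N^r$, and each line carries two points of curves of genus $r(N-1)$.
This is the setting of the $sl_{r+1}$ chiral Potts model \cite{BKMS,DJMM1}.

\section{Minimal representations at roots of unity}\label{sec:rep}

\subsection{Quantum affine algebras}
Let $U_q$ be the untwisted quantum affine algebra of $\g$ at level zero. Its
generators are $e_i,f_i,k_i^{\pm1}$ $(0\le i\le r)$, and its coproduct is
\[
\Delta e_i=e_i\ot1+k_i\ot e_i,\qquad
\Delta f_i=f_i\ot k_i^{-1}+1\ot f_i,\qquad \Delta k_i=k_i\ot k_i .
\]
Let $\cA\subset\C(q)$ be the local ring at $\ve$, and $U_\cA$ the
$\cA$-subalgebra with these generators. We work with
$U=U_\cA/(q-\ve)U_\cA$. All modules are finite dimensional.

The algebra $U_\cA$ is also generated by the Drinfeld generators
$x^\pm_{i,n},h_{i,n},k_i^{\pm1}$ $(1\le i\le r)$. Indeed $e_0$ and $f_0$ are,
up to Cartan factors, iterated $q$-commutators of these, with coefficients in
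$\cA$ \cite{Be,J}. Put $x_i^\pm(z)=\sum_nx^\pm_{i,n}z^{-n}$ and
\[
\psi_i^\pm(z)=\sum_n\psi^\pm_{i,n}z^{-n}
=k_i^{\pm1}\exp\Bigl(\pm(q_i-q_i^{-1})\sum_{n>0}h_{i,\pm n}z^{\mp n}\Bigr).
\]
The $k_i$ and $h_{i,n}$ commute with each other. We shall also use the relations
\begin{gather}
k_ix^\pm_{j,n}k_i^{-1}=q^{\pm b_{ij}}x^\pm_{j,n},\qquad
[h_{i,l},x^\pm_{j,n}]=\pm\frac{[la_{ij}]_{q_i}}{l}\,x^\pm_{j,n+l},\label{hx}\\
[x^+_{i,n},x^-_{i,0}]=\frac{\psi^+_{i,n}-\psi^-_{i,n}}{q_i-q_i^{-1}},\label{pm}\\
(z-q^{b_{ij}}w)\,x_i^+(z)x_j^+(w)=(q^{b_{ij}}z-w)\,x_j^+(w)x_i^+(z).\label{xx}
\end{gather}
For $n>0$ the element $h_{i,n}$ is a polynomial in $e_0,\dots,e_r$, homogeneous
of degree $n(\alpha_0+\theta)$. As a character of $T$, $\alpha_0$ means
$-\theta$.

\subsection{Central characters}
The center $\cZ$ of $U$ has the Poisson bracket
$\{x,y\}=[\tilde x,\tilde y]/(q-\ve)\bmod(q-\ve)$, where $\tilde x,\tilde y$ are
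lifts to $U_\cA$. Let $\widehat\Omega\supset\Omega$ be the group of pairs of
formal loops at $0$ and $\infty$ that satisfy the boundary conditions defining
$\Omega$.

\begin{theorem}[Beck and Kac {\cite[\S\S2--6, Theorems 5.3 and 6.6]{BK}}]
\label{th:BK}
The center $\cZ$ is a Hopf subalgebra containing
$e_i^N,f_i^N,k_i^{\pm N},(x^\pm_{i,n})^N$ and $h_{i,Nn}$. There is an
isomorphism of Poisson groups $\operatorname{Spec}\cZ\simeq\widehat\Omega$,
compatible with the root gradings, with the following properties.

\emph{(a)} The dual Lie algebra of $\widehat\Omega$ is $\g[u^{\pm1}]$. The
symplectic leaves are the connected components of the intersections of
$\widehat\Omega$ with the double cosets of $K$.

\emph{(b)} The central character of an irreducible module lies in $\Omega$.

\emph{(c)} The $k_i^N$ and $h_{i,Nn}$ are the coordinates of the middle factor
in the Gauss decomposition $L=n_-\,t\,n_+$. Explicitly,
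\begin{equation}\label{gauss}
\prod_{s=0}^{N-1}\psi^\pm_i(\ve^sz)=\alpha_i(t(u))^{-1},\qquad u=z^N.
\end{equation}
\end{theorem}

We have normalized the isomorphism to suit our conventions. In \cite{BK} the
Cartan part is indexed by the weight lattice and the group is simply connected.
As $N$ is prime to the index of the root lattice, the additional generators can
be taken central. Omitting them gives the adjoint form stated here.

If $\cZ$ acts on $V\neq0$ by scalars, let $\chi(V)\in\Omega$ be the
corresponding loop. For $c\in T$, let $V^c$ be the twist of $V$ by the Hopf
automorphism $e_i\mapsto\alpha_i(c)e_i$, $f_i\mapsto\alpha_i(c)^{-1}f_i$.
For $t\in T[2]$, let $\C_t$ be the one dimensional module with
$k_i=\alpha_i(t)$. Then
\begin{equation}\label{chi}
\chi(V\ot V')=\chi(V)\chi(V'),\qquad
\chi(V^c)=c^{-N}\chi(V)c^N,\qquad \chi(\C_t)=t.
\end{equation}
We call $V\ot\C_t$ a \emph{sign twist} of $V$. Neither kind of twist changes the
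action of $h_{i,n}$ for $n>0$.

\subsection{Minimal representations}
A \emph{lift} of a type $D$ is a tuple $P=(P_1,\dots,P_r)$ of monic polynomials
with $\prod_sP_i(\ve^sz)=D_i(z^N)$. There are finitely many lifts. We say that a
module $V$ has \emph{label} $P$ if
\begin{equation}\label{label}
\frac{\tr_Vh_{i,n}}{\dim V}=-\frac1{n(\ve_i-\ve_i^{-1})}\sum_{P_i(w)=0}w^n
\qquad(1\le i\le r,\ n>0,\ N\nmid n),
\end{equation}
where roots are counted with multiplicity. The power sums with $N\mid n$ are
fixed by $D$, so at most one lift of $D$ satisfies \eqref{label}.

\begin{proposition}\label{pr:min}
Let $L\in\Omega_D$. Every nonzero module with central character $L$ has
dimension at least $N^{|D|}$. The label gives a bijection from the isomorphism
classes of those of dimension $N^{|D|}$ to the lifts of $D$.
\end{proposition}

We call the modules of dimension $N^{|D|}$ \emph{minimal} and denote them by
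$V(L,P)$. They are irreducible by the dimension bound.

\begin{proof}
Lemma \ref{le:std} constructs certain modules, called standard. By that lemma
and Lemma \ref{le:rigid}, the assertion holds on a dense Zariski open subset
$\Omega_D^\circ\subset\Omega_D$, over which all minimal modules are standard.

For arbitrary $L$, Lemma \ref{le:flow} gives a holomorphic family of bijections
$V\mapsto g_tV$, $t\in\C^M$, from the modules over $L$ to those over a loop
$L_t\in\Omega_D$. We can arrange that $L_t\in\Omega_D^\circ$ for one $t$, and
hence for all $t$ outside a proper analytic subset. The bijections preserve
dimension, which proves the bound. If $V$ is minimal, then $\tr_{g_tV}h_{i,n}$
$(N\nmid n)$ is holomorphic in $t$ and takes finitely many values on a dense set.
It is therefore constant. So the bijections preserve labels.
\end{proof}

Letting $t\to0$ in this proof shows that every minimal module is a limit of
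modules isomorphic to standard ones with the same label.

\subsection{Tensor products}

\begin{proposition}\label{pr:tensor}
Suppose that the type of $LL'$ is the sum of the types of $L$ and $L'$. Then
$V(L,P)\ot V(L',P')\simeq V(LL',PP')$.
\end{proposition}

\begin{proof}
The tensor product is minimal by \eqref{chi} and its dimension. It remains to
find its label. We show that $V\ot V'$ satisfies \eqref{label} with $PP'$ for
any two minimal modules $V,V'$ with labels $P,P'$.

This is a closed condition, so we may assume that $V$ and $V'$ are standard.
Standard modules vary continuously with their labels. Hence we may also assume
that all the roots of all $P_i,P_i'$ are linearly independent over
$\mathbb Q(\ve)$. The two loops then have no common singular point, so
$V\ot V'$ is minimal. Its label arises from $PP'$ by multiplying each root by a
power of $\ve$.

The element $\Delta h_{i,1}-h_{i,1}\ot1-1\ot h_{i,1}$ is a sum of tensors
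$y\ot y'$, where $y$ has a nonzero weight between $-\theta$ and $\theta$. By the
assumptions on $N$, conjugation by some $k_j$ multiplies $y$ by a scalar
different from $1$. Thus $\tr_Vy=0$, and the left side of \eqref{label} with
$n=1$ is additive under tensor products. By linear independence, all the powers
of $\ve$ above equal $1$.
\end{proof}

Following the type $A$ models, we equip each module $V$ with a twist $c\in T$.
The \emph{loop of the pair} $(V,c)$ is $\chi(V)c^{-N}\in\widetilde\Omega$.

\begin{corollary}\label{co:crit}
Let $V,V'$ be minimal. Suppose that the loops $\mathsf L,\mathsf L'$ of $(V,c)$
and $(V',c')$ have no common singular point. Then $V\ot V'^{\,c}$ and
$V'\ot V^{c'}$ are irreducible. They are isomorphic if and only if
$\mathsf L\mathsf L'=\mathsf L'\mathsf L$.
\end{corollary}

\begin{proof}
Both are minimal with label $PP'$. By \eqref{chi} their central characters are
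$\mathsf L\mathsf L'(cc')^N$ and $\mathsf L'\mathsf L(cc')^N$.
\end{proof}

\section{Quantum $R$ matrices on the curves $X_\lambda$}\label{sec:main}

\subsection{Main theorem}
Let $\mathsf P$ be the permutation of the factors of $\C^d\ot\C^d$.

\begin{theorem}\label{th:main}
Let $\g$ be any simple Lie algebra, and let $\Sigma$ be as in Proposition
\ref{pr:comm}. Let $\lambda_1,\dots,\lambda_m$ be nonzero dominant coweights
with sum $\Lambda\in Q^\vee$, and put $d=N^{\langle\rho,\Lambda\rangle}$.
There exist an irreducible variety $S$ with a dominant, generically finite map
to $X_{\lambda_1}\times\dots\times X_{\lambda_m}$, an algebraic family
$(V_s,c_s)_{s\in S}$ of irreducible $U$-modules on $\C^d$ with twists, and a
rational map
\[
R:S\times S\dashrightarrow GL(\C^d\ot\C^d)
\]
with the following properties.

\emph{(i)} For generic $s,s'$, the matrix $\check R(s,s')=\mathsf PR(s,s')$ is
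the unique intertwiner, up to a scalar,
\[
V_s\ot V_{s'}^{\,c_s}\longrightarrow V_{s'}\ot V_s^{\,c_{s'}}.
\]

\emph{(ii)} $R$ satisfies the Yang-Baxter equation \eqref{ybe}, and
$R(s,s)=\mathsf P$.

\emph{(iii)} Let $m=1$ and $\lambda=\lambda_1$. Suppose that
\[
R(s,s')=f(s,s')\,\bigl(A(s)\ot A(s')\bigr)\,R'(\phi(s),\phi(s'))\,
\bigl(A(s)\ot A(s')\bigr)^{-1}
\]
for a nonconstant map $\phi$ from $S$ to a curve $Y$ and rational functions
$f,A,R'$, with $f$ scalar. Then $S\to X_\lambda$ factors rationally through $Y$.
In particular the genus of $Y$ is at least \eqref{genus}.
\end{theorem}

\begin{remark}
By (ii), each of these $R$ matrices defines a vertex model with commuting
transfer matrices. Their logarithmic derivative is a nearest neighbor
Hamiltonian. The cover $\Sigma$ depends on $2r$ branch points, or on $2r-1$
moduli after rescaling $u$. For $r=1$ this matches the single modulus of the
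chiral Potts model.
\end{remark}

\subsection{Proof}
We first construct the family. Take the pairs $(\mathbf p,\mathsf L)$ of
Proposition \ref{pr:comm}(ii). Adjoin $z_1,\dots,z_m\in\C^\times$ and $c\in T$
subject to
\[
z_l^N=u(p_l),\qquad c^{2N}[\mathsf L(0)][\mathsf L(\infty)]=1 .
\]
The resulting constructible set contains an irreducible variety $S_0$ that is
dominant and generically finite over $\prod_lX_{\lambda_l}$. For $s\in S_0$ put
\[
L_s=\mathsf L_s\,c_s^N\in\Omega,\qquad
P_{s,i}(z)=\prod_l(z-z_l)^{\langle\alpha_i,\lambda_l\rangle},\qquad
V_s=V(L_s,P_s).
\]
This makes sense because $L_s$ has type $\lambda_l$ at $u(p_l)$, by
Proposition \ref{pr:comm}(i). The dimension of $V_s$ is $d$.

Let $\mathrm{Rep}_d$ be the affine variety of representations of $U$ on $\C^d$.
Having central character $L_s$ and label $P_s$ defines a closed subset of
$S_0\times\mathrm{Rep}_d$. It maps onto $S_0$ by Proposition \ref{pr:min}.
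So it contains an irreducible variety $S$ that is dominant and generically
finite over $S_0$. We shrink $S$ to make it smooth. Over $S$ the modules $V_s$
form an algebraic family.

(i) The loops $\mathsf L_s$ lie in the commutative group $\cT$. For generic
$s,s'$ they have no common singular point. By Corollary \ref{co:crit}, the space
of intertwiners is then spanned by one invertible matrix. The intertwining
equations are linear, with coefficients regular on $S\times S$. So this matrix
can be chosen rational in $(s,s')$, and a nonzero intertwiner exists at every
point of $S\times S$.

(ii) By Proposition \ref{pr:comm}(i), the type of $\mathsf L_s^2$ is twice that
of $\mathsf L_s$. Hence $V_s\ot V_s^{c_s}$ is minimal, and its only
endomorphisms are scalars. Near the diagonal the intertwiners therefore form a
line bundle. With the normalization $\tr\check R=d^2$, the matrix $\check R$ is
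regular there and $\check R(s,s)=1$.

For generic $s_1,s_2,s_3$, Proposition \ref{pr:tensor} shows that
$V_{s_1}\ot V_{s_2}^{c_{s_1}}\ot V_{s_3}^{c_{s_1}c_{s_2}}$ is irreducible.
The twists are commuting Hopf automorphisms. So both products in
\[
\check R_{12}(s_2,s_3)\check R_{23}(s_1,s_3)\check R_{12}(s_1,s_2)
=\eta\,\check R_{23}(s_1,s_2)\check R_{12}(s_1,s_3)\check R_{23}(s_2,s_3)
\]
intertwine this module with the one in the reverse order. By Schur's lemma the
equality holds for some scalar $\eta$. Taking determinants gives $\eta^{d^3}=1$.
As $\eta$ is rational on the irreducible variety $S^3$, it is constant.

Now invert both sides, and use that $\check R(s,s')^{-1}$ is proportional to
$\check R(s',s)$. The three scalar factors cancel. We get the same equation for
$(s_3,s_2,s_1)$, with $\eta^{-1}$ in place of $\eta$. Thus $\eta^2=1$. Since $d$
is odd, $\eta=1$, which is \eqref{ybe}.

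(iii) Regard $R'$ as a rational map from $Y\times Y$ to a projective space. It
is defined at the generic point of the diagonal, where it equals $\mathsf P$ by
(ii). Let $s,s'$ lie in a generic fiber of $\phi$, and put $M=A(s')A(s)^{-1}$.
By continuity, $M\ot M^{-1}$ intertwines the two modules in (i).

Mark the operators on $V_{s'}$ by a prime. The intertwining relation for $k_j$
gives $Mk_jM^{-1}=\sigma_jk_j'$ for a scalar $\sigma_j$. The operators
$e_j,f_j,e_j',f_j'$ are traceless. In the relation for $e_j$, take the trace
over the second factor. In the relation for $f_j$, project the first factor onto
the traceless matrices. This gives
\[
Me_jM^{-1}=e_j',\qquad Mf_jM^{-1}=\sigma_j^{-1}f_j'.
\]
The relation between $[e_j,f_j]$ and $k_j^{\pm1}$ now forces $\sigma_j^2=1$.
So $V_s$ is isomorphic to a sign twist of $V_{s'}$. It follows that
$P_s=P_{s'}$, and that $\mathsf L_{s'}^{-1}\mathsf L_s\in\cT$ is a constant loop.
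The first fact says that $s$ and $s'$ have the same $z_1$. The second says that
$t_{\mathsf L_s}$ and $t_{\mathsf L_{s'}}$ have the same orders everywhere, so
$s$ and $s'$ have the same $p_1$. Thus $S\to X_\lambda$ is constant on the
generic fibers of $\phi$.
\qed

\subsection{Cyclic $\boldsymbol{q}$-oscillator representations}
Let $\g=sp_{2r}$ with $r\ge2$, and take $m=1$, $\lambda=\theta^\vee$. Let
$\mathcal B$ be the algebra generated by $\mathbf a^\pm,\mathbf k^{\pm1}$ with
\[
\mathbf k\mathbf a^\pm=q^{\pm1}\mathbf a^\pm\mathbf k,\qquad
\mathbf a^+\mathbf a^-=\frac{\mathbf k-\mathbf k^{-1}}{q-q^{-1}},\qquad
\mathbf a^-\mathbf a^+=\frac{q\mathbf k-q^{-1}\mathbf k^{-1}}{q-q^{-1}}.
\]
For $x\in\C^\times$, the representation in \cite[Proposition 3]{KO} comes from
the homomorphism $U_q(C_r^{(1)})\to\mathcal B^{\ot r}$ \cite{Ha,KOS} given, with
$0<j<r$, by
\begin{align*}
e_0&=x(\mathbf a_1^+)^2,& f_0&=x^{-1}(\mathbf a_1^-)^2/[2]_q^2,&
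k_0&=-q\mathbf k_1^2,\\
e_j&=\mathbf a_j^-\mathbf a_{j+1}^+,& f_j&=\mathbf a_j^+\mathbf a_{j+1}^-,&
k_j&=\mathbf k_j^{-1}\mathbf k_{j+1},\\
e_r&=(\mathbf a_r^-)^2/[2]_q^2,& f_r&=(\mathbf a_r^+)^2,&
k_r&=-q^{-1}\mathbf k_r^{-2}.
\end{align*}
At $q=\ve$, let the $j$th factor act on $\C^N$ by
$\mathbf k|n\rangle=\mu_j\ve^n|n\rangle$ and
$\mathbf a^+|n\rangle=\nu_j|n+1\rangle$, where $n\in\Z/N$ and
$\mu_j,\nu_j\in\C^\times$. We call the resulting $U$-modules \emph{cyclic
$q$-oscillator representations}.

\begin{proposition}
In a suitable coordinate $p$ on $C_\lambda$, the curve $X_\lambda$ is
\[
z^N=\kappa\prod_{j=1}^r\frac{p^2-y_j'^{\,2}}{p^2-y_j^2}
\]
for constants $\kappa,y_j,y_j'$. For generic $s$, the module $V_s$ is a sign
twist of a cyclic $q$-oscillator representation. For $0\le j\le r$ it satisfies
\[
(\alpha_j(c_s)k_j)^N=\frac{A_{j+1}}{A_j},\qquad
(\alpha_j(c_s)k_j^{-1})^N=\frac{A'_{j+1}}{A'_j},\qquad
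e_j^N=\gamma_j\Bigl(1-\frac{A_{j+1}}{A_j}\Bigr),
\]
where the $\gamma_j$ are constants. Here $A_j=(y_j-p)/(y_j+p)$ for
$1\le j\le r$, $A_0=A_1^{-1}$ and $A_{r+1}=A_r^{-1}$. The $A_j'$ are defined in
the same way from the $y_j'$.
\end{proposition}

\begin{proof}
The cover $C_\lambda\to\PP^1$ has degree $2r$ and total ramification $4r-2$. So
$C_\lambda$ is rational. Choose a coordinate $y$ in which $-1\in W$ acts by
$y\mapsto-y$. Then $u$ is a function of $y^2$, with poles $\pm y_j$ and zeros
$\pm y_j'$. This gives the equation of the curve.

The loop $\mathsf L_s$ has only one singular point, so it lifts to $Sp_{2r}$.
Its eigenvalue in the vector representation is a function $f$ on $C_\lambda$
with one zero, one pole and $f(y)f(-y)=1$. Hence $f^{\pm1}=\pm(y-p)/(y+p)$.
Evaluate \eqref{gauss} at $u=\infty$ and $u=0$, and label the points $\pm y_j$
and $\pm y_j'$ accordingly. This gives the first two formulas. For the third,
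note that $\Delta e_j^N=e_j^N\ot1+k_j^N\ot e_j^N$ takes the same value on the
two modules in Theorem \ref{th:main}(i).

In a cyclic $q$-oscillator representation $e_0^N\neq0$. So each irreducible
constituent has a nonconstant loop, and all its $v_i$ are at least $1$. By
Proposition \ref{pr:min} the representation is minimal, with
$\sum\lambda_a=\sum\alpha_i^\vee=\theta^\vee$. As $\theta^\vee$ is a fundamental
coweight, there is one singular point and the label has one root. Changing $x$
rescales this root, so every such label occurs.

The images of $e_i^N,f_i^N,k_i^N$ are central in $\mathcal B^{\ot r}$ at
$q=\ve$. The flows of Lemma \ref{le:flow} therefore lift to
$\mathcal B^{\ot r}$-modules. They are again complete: the factors of the
Hamiltonian stay fixed, the $\mathbf k_j$ obey linear equations, and the other
generators are then found by integration. By Lemma \ref{le:leaf} and Proposition
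\ref{pr:min}, every minimal module of this type is a sign twist of a
$\mathcal B^{\ot r}$-module. For $V_s$ the first two formulas give
$\mathbf k_j^{4N}=(A_j/A_j')^2$, which is generically different from $1$. So all
$\mathbf a_j^\pm$ are invertible, and the module is cyclic.
\end{proof}

\appendix
\section{Lemmas on representations at roots of unity}\label{app:lem}

\subsection{Drinfeld currents}
For $w\in\C^\times$, let $A_{j,w}$ be the tuple of rational functions with $i$th
component $(\ve^{b_{ij}}z-w)/(z-\ve^{b_{ij}}w)$.

Let $V$ be a module. By \eqref{hx}, the operator
$\pm\operatorname{ad}h_{j,1}/[2]_{\ve_j}$ acts on the span of the $x^\pm_{j,n}$
in $\operatorname{End}V$ as the invertible shift $n\mapsto n+1$. Its generalized
eigenspaces give a finite decomposition
\[
x^\pm_{j,n}=\sum_{w\in\C^\times}x^\pm_{j,n}[w],
\]
in which $x^\pm_{j,n}[w]$ is $w^n$ times a polynomial in $n$. By \eqref{pm},
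the series $\psi_i^\pm(z)$ are expansions of a single rational function
$\psi_i(z)$. Write $V=\bigoplus V_\Phi$ for the decomposition into generalized
joint eigenspaces, where $\Phi=(\Phi_i(z))_i$. By \eqref{hx}, $x^\pm_{j,n}[w]$
maps $V_\Phi$ into $V_{\Phi A_{j,w}^{\pm1}}$. Put
$X_{i,n}(\omega)=\sum_{w^N=\omega}x^+_{i,n}[w]$.

\begin{lemma}\label{le:power}
We have $(x^+_{i,n})^N=\sum_\omega X_{i,n}(\omega)^N$, and $X_{i,n}(\omega)^N$
is $\omega^n$ times a polynomial in $n$.
\end{lemma}

\begin{proof}
Expand $(x_{i,n}^+)^N$ into words $x^+_{i,n}[w_1]\cdots x^+_{i,n}[w_N]$, and
group them by the multiset $\{w_1,\dots,w_N\}$. Such a word multiplies $\Phi$ by
$\prod_sA_{i,w_s}$. If two multisets give the same factor, its $i$th component
shows that their difference is invariant under multiplication by $\ve_i^4$, and
hence by $\ve$. Two distinct multisets of size $N$ with this property are both
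full cosets $\{w\mid w^N=\omega\}$.

So a multiset that is not a coset gives a nontrivial factor shared by no other
multiset. Its total contribution vanishes, because the central element
$(x^+_{i,n})^N$ preserves each $V_\Phi$. Only the cosets remain, both in
$(x^+_{i,n})^N$ and in $X_{i,n}(\omega)^N$. The product of the elements of the
coset $\{w\mid w^N=\omega\}$ is $\omega$.
\end{proof}

Let $D$ be a type with $\sum\lambda_a\in Q^\vee$. We call a character of $\cZ$
\emph{separated} for $D$ if it has the values
\begin{equation}\label{sep}
\prod_s\psi_i(\ve^sz)=\mathrm{const}\cdot D_i(u)\prod_{j,k}(u-\omega_{jk})^{-a_{ji}},
\qquad
(x^+_{i,n})^N=\sum_{k=1}^{v_i}\xi_{ik}\,\omega_{ik}^n .
\end{equation}
Here $\xi_{ik},\omega_{ik}\in\C^\times$, and the $|D|$ numbers $\omega_{ik}$ are
required to be distinct and not to be roots of any $D_j$.

\subsection{Difference operators}
Put
\[
\phi_{ii}(z,w)=\frac1{(z-w)(z-q_i^{-2}w)},\qquad
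\phi_{ij}(z,w)=\prod_{l=0}^{-a_{ji}-1}(z-q_j^{a_{ji}+2l}w)\quad(i\neq j).
\]
At $q=\ve$, the ratio $\phi_{ij}(z,\ve_j^2w)/\phi_{ij}(z,w)$ is a constant
multiple of the $i$th component of $A_{j,w}$.

Adjoin a branch of $q^{1/2}$ to $\cA$. Let $\mathcal W$ be the $\cA$-algebra with
invertible generators $w_{ik}^{1/2},\mathsf T_{ik}$ $(1\le k\le v_i)$, in which
$w_{ik}^{1/2}\mathsf T_{ik}=q_i\mathsf T_{ik}w_{ik}^{1/2}$ and all other pairs
commute. Localize it at the elements $w_{ik}-q^nw_{il}$ $(k\ne l)$. For each lift
$P$ of $D$ there is a homomorphism $U_\cA\to\mathcal W$ of the form
\begin{equation}\label{gklo}
\begin{gathered}
\psi_i(z)\mapsto\kappa_i\,P_i(z)\prod_{j,k}\phi_{ij}(z,w_{jk}),\\
x^+_{i,n}\mapsto\sum_k\mathsf T_{ik}\,w_{ik}^n\,\beta^+_{ik},\qquad
x^-_{i,n}\mapsto\sum_kw_{ik}^n\,\beta^-_{ik}\,\mathsf T_{ik}^{-1}.
\end{gathered}
\end{equation}
This is \cite[Theorem 3.1]{GKLO}, proved in \cite[Theorem 7.1]{FT}. The
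$\kappa_i$ are monomials in the $w_{jk}^{1/2}$. The $\beta^\pm_{ik}$ are explicit
rational functions of the $w_{jk}^{1/2}$, which are defined and nonzero at
$q=\ve$. Both depend continuously on square roots of the roots of $P$.

At $q=\ve$, the irreducible $\mathcal W$-modules have dimension $N^{|D|}$. They
are parametrized by an open subset $\mathbb T$ of a torus of dimension $2|D|$,
with coordinates $w_{ik}^{N/2}$ and $\mathsf T_{ik}^N$. We call the $U$-modules
obtained from generic points of $\mathbb T$, and their sign twists,
\emph{standard}.

\begin{lemma}\label{le:std}
The standard modules have label $P$. Their central characters are separated, lie
in $\Omega_D$, and include a dense Zariski open subset of $\Omega_D$.
\end{lemma}

\begin{proof}
The basis vectors are indexed by the tuples $(w_{ik})$ of $N$th roots of fixed
numbers $\omega_{ik}$. At a generic point they have distinct eigenvalues $\Phi$,
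and all $\beta^\pm_{ik}$ are nonzero. So the module is irreducible over $U$.
For $N\nmid n$ the operator $w_{ik}^n$ has trace zero, which gives
\eqref{label}. Formula \eqref{gklo} and Lemma \ref{le:power} give \eqref{sep},
with $\xi_{ik}$ equal to $\mathsf T_{ik}^N$ times a nonzero function of the
$w_{jl}^{N/2}$. Sign twists preserve these properties.

By irreducibility, $\cZ$ maps into the center of $\mathcal W$ at $q=\ve$. The
induced map $\mathbb T\to\widehat\Omega$ is Poisson, since both brackets come
from commutators. So the symplectic leaf through a point $L$ of its image has
dimension at most $2|D|$. By Theorem \ref{th:BK}(b), $L$ is rational, say of
type $(\lambda_a')$. Theorem \ref{th:BK}(a) and Lemma \ref{le:leaf} give
\[
\sum_a\langle2\rho,\lambda_a'\rangle\le2|D|=\sum_a\langle2\rho,\lambda_a\rangle.
\]

Let $\varpi$ be a dominant character of $T$, and write $L=n_-tn_+$. Then
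$\varpi(t)$ is a matrix element of $L$ in the representation of highest weight
$\varpi$. Its order at $a$ is therefore at least
$-\langle\varpi,\lambda_a'\rangle$. If $\lambda_a\neq0$, this order equals
$-\langle\varpi,\lambda_a\rangle$ by \eqref{gauss} and \eqref{sep}. Hence
$\langle\varpi,\lambda_a'-\lambda_a\rangle\ge0$ for all $a$ and all dominant
$\varpi$. Together with the displayed inequality, this forces
$\lambda_a'=\lambda_a$. Thus $L\in\Omega_D$.

The $2|D|$ independent parameters $\omega_{ik},\xi_{ik}$ are determined by $L$ up
to order. So the image of $\mathbb T$ is dense in a component of $\Omega_D$. The
sign twists reach the other components by Lemma \ref{le:leaf}.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{le:rigid}
Let $V\neq0$ have a central character that is separated for $D$. Then
$\dim V\ge N^{|D|}$. If equality holds, then some lift of $D$ is a label of $V$,
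and $V$ is determined by its central character and this label.
\end{lemma}

\begin{proof}
Fix an $N$th root of each $\omega\in\C^\times$. Attach to $\Phi$ the vectors
\[
\Bigl(\sum_{s\in\Z/N}s\,\ord_{\ve^s\omega^{1/N}}\Phi_i\Bigr)_i\in(\Z/N)^r
\qquad(\omega\in\C^\times).
\]
Multiplication of $\Phi$ by $A_{j,w}$ adds $-2(b_{ij})_i$ to the vector with
$\omega=w^N$, and leaves the others unchanged. The matrix $-2(b_{ij})$ is
invertible modulo $N$. So $V$ acquires a grading by $\bigoplus_{j,\omega}\Z/N$,
in which $x^\pm_{j,n}[w]$ has degree $\pm\mathbf e_{j,w^N}$.

Compare Lemma \ref{le:power} with \eqref{sep} as functions of $n$. We get
\begin{equation}\label{cycle}
X_{i,0}(\omega_{ik})^N=\xi_{ik}\ne0 .
\end{equation}
The set of degrees of $V$ is thus stable under the group
$\Gamma\simeq(\Z/N)^{|D|}$ generated by the elements
$\mathbf e_{ik}=\mathbf e_{i,\omega_{ik}}$. This proves the bound.

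Suppose that equality holds. Then $V$ has a basis $|\gamma\rangle$ indexed by a
coset of $\Gamma$, with eigenvalues $\Phi^\gamma$. The operator $x^\pm_{i,n}$
connects $\gamma$ only to the vertices $\gamma\pm\mathbf e_{ik}$. Consider the
edge from $\gamma$ to $\gamma+\mathbf e_{ik}$. By \eqref{hx}, the matrix elements
of $x^+_{i,n}$ and $x^-_{i,n}$ on it are both constant multiples of
$w_{ik}(\gamma)^n$, for an $N$th root $w_{ik}(\gamma)$ of $\omega_{ik}$. The one
for $x_{i,n}^+$ is nonzero by \eqref{cycle}.

By \eqref{pm}, $\Phi_i^\gamma$ has at most simple poles, located among the points
$w_{ik}(\gamma)$ and $w_{ik}(\gamma-\mathbf e_{ik})$. By \eqref{sep}, its orders
at the $N$th roots of $\omega_{ik}$ add up to $-2$. So these two points are
distinct poles, and $\Phi_i^\gamma$ has no zero among those roots.

The same holds for $\Phi^{\gamma+\mathbf e_{ik}}=\Phi^\gamma A_{i,w}$, where
$w=w_{ik}(\gamma)$. The $i$th component of $A_{i,w}$ vanishes at $\ve_i^{-2}w$.
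This point must therefore be the second pole of $\Phi_i^\gamma$. It follows that
the step $\mathbf e_{ik}$ multiplies $w_{ik}$ by $\ve_i^2$. The other steps do
not move these two poles, so they leave $w_{ik}$ fixed.

The basis is thus indexed by all tuples $(w_{ik})$ of $N$th roots, and
\[
\Phi_i^\gamma=\kappa_i(\gamma)\,P_i(z)\prod_{j,k}\phi_{ij}(z,w_{jk}(\gamma)),
\]
where $P_i$ is a monic rational function independent of $\gamma$. The factors
$\phi_{ii}$ account for all poles of $\Phi_i^\gamma$. Since $-a_{ji}<N$, for any
given point we can choose $\gamma$ so that no $\phi_{ij}$ with $j\ne i$ vanishes
there. Hence $P_i$ has no poles. By \eqref{sep}, $P$ is a lift of $D$, and it is
a label of $V$ as in Lemma \ref{le:std}.

The relation $\Phi_i^\gamma(0)\Phi_i^\gamma(\infty)=1$ fixes
$\kappa_i(\gamma)^2$, and the value of $k_i^N$ fixes $\kappa_i(\gamma)^N$. So two
modules with the same central character and label have the same $\Phi^\gamma$.
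On each edge, take the ratio of their matrix elements of $x^+_{i,0}$. The
product of these ratios around an elementary square is $1$ by \eqref{xx}, whose
coefficients do not vanish because the $\omega_{ik}$ are distinct. The product
along each $N$-cycle is $1$ by \eqref{cycle}. A rescaling of the basis therefore
makes the operators $x^+_{i,n}$ agree. Finally, the coefficient of
$w_{ik}(\gamma)^n$ in \eqref{pm} determines the matrix element of $x^-_{i,n}$ on
each edge.
\end{proof}

\subsection{Hamiltonian flows}

\begin{lemma}\label{le:flow}
Let $L,L'$ lie in the same component of $\Omega_D$. There is a holomorphic family
$(g_t)_{t\in\C^M}$ of automorphisms of each $\mathrm{Rep}_n$, commuting with
conjugation and with $g_0=1$, such that the following holds. If there are
modules with central character $L$, then $g_t$ maps them bijectively to those
with a central character $L_t\in\Omega_D$, and $L_t=L'$ for some $t$.
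\end{lemma}

\begin{proof}
For $y\in\{e_i^N,f_i^N,k_i^N\}$, the operator $\partial=[y,\cdot\,]/(q-\ve)$
induces a derivation of $U$. It defines a flow $\dot\pi=\pi\circ\partial$ on
$\mathrm{Rep}_n$. For $y=e_i^N$ we have
\[
\partial e_i=0,\qquad \partial k_j^{\pm1}\in\C\,e_i^Nk_j^{\pm1},\qquad
\partial e_j\in\sum_s\C\,e_i^se_je_i^{N-s},
\]
and $\partial f_j$ is a polynomial in $e_i$ and $k_i^{\pm1}$. The flow is thus
given by linear equations with constant coefficients, followed by one
integration. So it is complete. The other two cases are similar.

On $\cZ$ the derivation is $\{y,\cdot\,\}$. By Taylor expansion, the flow
preserves the property of having a central character, and it moves this
character along the Hamiltonian flow of $y$.

The differentials at the identity of the $e_i^N$, and of the $f_i^N$, generate
the positive and the negative nilpotent parts of $\g[u^{\pm1}]$. Induction on the
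root grading shows that $e_i^N,f_i^N,k_i^{\pm N}$ generate $\cZ$ as a Poisson
algebra. The iterated brackets of their Hamiltonian vector fields therefore span
the tangent spaces of each leaf. By the Chow-Rashevskii theorem, a composite of
finitely many of these flows takes $L$ to $L'$. Let $g_t$ be this composite with
variable times.
\end{proof}

\section{Maximality and the number of branch points}\label{app:sharp}

A curve of high genus can always be found inside a larger rational parameter
space. The first statement below shows that, among minimal modules, our curves
do not arise in this way. The second shows that a cover with reflections as its
local monodromies supports the construction only if it has $2r$ branch points.
We take $m=1$.

\begin{proposition}
\emph{(i)} Let $s\in S$ and let $V'$ be minimal. Suppose that
$V_s\ot V'^{\,c_s}\simeq V'\ot V_s^{c'}$. Then the loop of $(V',c')$ lies in
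$\cT$. In particular, for generic $a\in\C^\times$, only finitely many such pairs
have type $\lambda$ at $a$ and no other singular point.

\emph{(ii)} Let $\Sigma'\to\PP^1$ be any connected Galois cover with group $W$
and local monodromies $w_b$. Suppose that, for $p$ in a nonempty open subset of
$\Sigma'$, there is an equivariant rational map $t_p:\Sigma'\to T$ that depends
holomorphically on $p$, has order $-\lambda$ at $p$, and is regular off $Wp$.
Then $\sum_b\operatorname{codim}\ft^{w_b}=2r$.
\end{proposition}

\begin{proof}
(i) By \eqref{chi}, the loop of $(V',c')$ commutes with $\mathsf L_s$. The orders
of $t_{\mathsf L_s}$ run over $-W\lambda$, which spans $\ft$. So no nontrivial
character of $T$ is trivial on $t_{\mathsf L_s}$. This element therefore
generates a Zariski dense subgroup of $T$ over $\C(\Sigma)$, and its centralizer
in $G$ is $T$. Hence the loop lies in $\cT$. Finiteness follows from Propositions
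\ref{pr:comm}(ii) and \ref{pr:min}.

(ii) Let $\omega$ be an equivariant $\ft^*$-valued holomorphic $1$-form on
$\Sigma'$. The form $\langle\omega,t_p^{-1}\partial_pt_p\rangle$ is
$W$-invariant, and has at most simple poles, all on $Wp$. Its residues are equal
and have sum zero. So $\langle\omega,\lambda\rangle$ vanishes at every $p$ in an
open set, and hence identically. By equivariance $\omega=0$. Thus the real
representation $\ft$ does not occur in $H^1(\Sigma',\C)$. By the Chevalley-Weil
formula its multiplicity there is $\sum_b\operatorname{codim}\ft^{w_b}-2r$.
\end{proof}

\end{document}
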